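\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\n{\mathbf n}
\def\p{\partial}
\def\ol{\overline}
\def\<{\langle}
\def\>{\rangle}
\def\II{\mathrm{II}}
\def\cK{\mathcal K}

\title[Reflecting Brownian motion in domains with corners]{Pathwise uniqueness for reflecting Brownian motion in curvilinear polyhedra and semialgebraic cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove pathwise uniqueness and strong existence, from every starting point, for normally reflecting Brownian motion in Lipschitz curvilinear polyhedra of any dimension. Reentrant edges and vertices with arbitrary angles are allowed. The faces may be of class $C^{1,1}$, or of class $C^{1,\alpha}$ for any $\alpha>0$ if they are definable in an o-minimal structure. The solutions satisfy a uniform stability estimate. In contrast, we construct a semialgebraic cone, smooth away from its vertex, in which uniqueness in law holds but no strong solution starts at the vertex.
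\end{abstract}

\maketitle

\section{Introduction}

Let $D\subseteq\R^n$, $n\ge2$, be a domain. We write $\Sigma$ for the set of boundary points near which $D$ is not one side of a $C^1$-hypersurface, and $\n$ for the inward unit normal on $\p D\setminus\Sigma$. Reflecting Brownian motion in $D$ is governed by the Skorokhod equation
\begin{equation}\label{eq:Sk}
X_t=X_0+W_t+\int_0^t\n(X_s)\,dL_s .
\end{equation}
Here $W$ is a Brownian motion on a filtered probability space. A \emph{solution} is a continuous adapted pair $(X,L)$ such that $X$ stays in $\ol D$, $L$ is nondecreasing, $L_0=0$, and $dL$ is carried by $\{t:X_t\in\p D\setminus\Sigma\}$. It is \emph{strong} if it is adapted to the filtration of $W$. \emph{Pathwise uniqueness} means that solutions with the same $W$ and the same starting point coincide.

The following cases are due to Tanaka \cite{T}, Lions and Sznitman \cite{LS}, Saisho \cite{S}, Bass, Burdzy, and Chen \cite{BBC}, and Bass and Burdzy \cite{BB06,BB08}.

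\begin{theorem}\label{thm:known}
Pathwise uniqueness holds in a bounded Lipschitz domain $D$ if
\begin{enumerate}
\item $D$ satisfies a uniform exterior ball condition, or
\item $n=2$ and the Lipschitz constant of $\p D$ is less than $1$, or
\item $\p D$ is of class $C^{1,\alpha}$ with $\alpha>1/2$.
\end{enumerate}
\end{theorem}

This leaves out nonconvex polyhedra, and even polygons with a sharp reentrant corner. Two solutions on opposite sides of such a corner are pushed apart, however close they are. We treat corners of this kind in all dimensions, with curved faces.

By a \emph{$C^{1,\alpha}$-polyhedron}, $0<\alpha\le1$, we mean a bounded Lipschitz domain $D$ with the following property. Each $z\in\p D$ has a neighborhood $O$ and a $C^{1,\alpha}$-diffeomorphism $\Phi:O\to\Phi(O)\subseteq\R^n$, called a \emph{chart}, such that $\Phi(z)=0$ and $\Phi(\ol D\cap O)=P\cap\Phi(O)$, where $P$ is a finite union of closed convex polyhedral cones. We call $D$ \emph{definable} if the charts can be chosen definable in one o-minimal expansion of the real field.

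\begin{theorem}\label{thm:C11}
In a $C^{1,1}$-polyhedron $D$, pathwise uniqueness holds and \eqref{eq:Sk} has a strong solution, for every starting point in $\ol D$.
\end{theorem}

Bass and Burdzy \cite{BB08} expect that the exponent $1/2$ in Theorem \ref{thm:known}(3) cannot be lowered. For definable domains there is no such threshold.

\begin{theorem}\label{thm:def}
The conclusion of Theorem \ref{thm:C11} holds in every definable $C^{1,\alpha}$-polyhedron, for any $\alpha>0$.
\end{theorem}

Since $\Sigma$ is polar, the difficulty in Theorem \ref{thm:C11} lies with starting points on edges and vertices. Both theorems follow from an estimate which is uniform up to these points.

\begin{theorem}\label{thm:stab}
Let $D$ be as in Theorem \ref{thm:C11} or \ref{thm:def}. There are $C,\beta>0$ such that any two solutions $X,Y$, driven by the same Brownian motion and started at points with $|X_0-Y_0|\le r$, satisfy
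\[
\P\Big(\sup_{t\le1}|X_t-Y_t|>\lambda r\Big)\le C\lambda^{-\beta},\qquad r>0,\ \lambda\ge1 .
\]
\end{theorem}

One might hope that tameness of the boundary alone, together with uniqueness in law, is enough. This is false, already for one conical point.

\begin{theorem}\label{thm:cone}
There is a connected open semialgebraic cone $\cK\subseteq\R^n$, for some $n$, whose boundary is a real analytic hypersurface away from $0$, with the following properties.
\begin{enumerate}
\item Solutions of \eqref{eq:Sk} started at $0$ exist and are unique in law.
\item There are two such solutions $X,Y$, driven by the same Brownian motion, with $X_1\ne Y_1$ almost surely.
\item No solution started at $0$ is strong.
\end{enumerate}
\end{theorem}

The proof of Theorem \ref{thm:stab} has two main ingredients.
\begin{enumerate}
\item \emph{Contraction near an edge.} Contact with a face projects $X-Y$ onto that face, a mechanism familiar from the work of Burdzy, Chen, and Jones \cite{BC,BCJ}. On the way to a reentrant edge the pair meets both faces again and again. The transversal part of $X-Y$ then shrinks fast enough that the edge rarely comes between $X$ and $Y$; see Lemma \ref{lem:step}.
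\item \emph{Gromov's inequality with a modulus of continuity,} in the form proved by Parusi\'nski and Rainer \cite{PR}. It makes the curvature of a definable $C^{1,\alpha}$-face integrable against $dL$; see Lemma \ref{lem:curv}.
\end{enumerate}

The cone $\cK$ is a thin neighborhood of the cone over a manifold on which nearby solutions repel each other. The link between such repulsion and the second fundamental form comes from the theory of gradient Brownian flows \cite{CCE}, and the use of negative moments from Baxendale and Stroock \cite{BS}. Burdzy, Chen, and Pal \cite{BCP} found repulsion outside a ball in a torus. Coordinates satisfying the Neumann condition were used in \cite{BB08}, which also contains a counterexample for a related equation with variable coefficients.

Our cone has large dimension and is not a Lipschitz domain. We do not decide whether pathwise uniqueness can fail in a semialgebraic Lipschitz domain of dimension $n\ge3$.

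Section \ref{sec:geom} describes the geometry of polyhedra, and Section \ref{sec:rbm} collects estimates for a single solution. Theorems \ref{thm:C11}--\ref{thm:stab} are proved in Section \ref{sec:stab} and Theorem \ref{thm:cone} in Section \ref{sec:cone}. Two consequences follow in Section \ref{sec:appl}.

\subsection*{Notation}
The distance from $x$ to $A$ is $d(x,A)$, with $d(x,\emptyset)=\infty$, and $B(x,r)$ is an open ball. For linear and bilinear maps, $|\cdot|$ is the Hilbert--Schmidt norm and $\|\cdot\|$ the operator norm. Constants $c,C>0$, and those implied by $\lesssim$, $\approx$, and $O(\cdot)$, depend only on the domain.

\section{Geometry of curvilinear polyhedra}\label{sec:geom}

Until the end of Section \ref{sec:stab}, $D$ is a $C^{1,\alpha}$-polyhedron which is definable if $\alpha<1$.

\subsection{Charts and thin sets}
We fix finitely many charts $\Phi:O\to B(0,r_\Phi)$ such that the sets $\Phi^{-1}(B(0,r_\Phi/2))$ cover $\p D$. We may assume that each $\Phi$ extends to a chart near $\ol O$, is bi-Lipschitz, and has an $\alpha$-H\"older derivative. For each chart we fix finitely many linear hyperplanes, called \emph{walls}, whose union contains $\p P$. A \emph{face function} is a function $\ell\circ\Phi$, where $\ell$ is a linear form whose kernel is a wall.

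\begin{definition}[Thin sets]
A set $A\subseteq\R^n$ is \emph{$j$-thin} if $A\cap B(x,s)$ can be covered by $C(s/\epsilon)^{n-j}$ balls of radius $\epsilon$, for all $x$ and all $0<\epsilon\le s$.
\end{definition}

Put $N_1:=\p D$. For $j=2,3$, let $N_j$ be the union of all $\Phi^{-1}(E)$, where $E$ is an intersection of walls of codimension at least $j$. Then $N_j$ is $j$-thin and $\Sigma\subseteq N_2$.

\subsection{A curvature bound}

\begin{lemma}\label{lem:curv}
We can enlarge $N_2$ to a nonempty bounded $2$-thin set so that the following holds with $\kappa:=C\,d(\cdot,N_2)^{\alpha-1}$. If $f$ is a face function and $f(x)=0\le f(y)$, then
\[
\<\nabla f(x),x-y\>\le\kappa(x)\,|\nabla f(x)|\,|x-y|^2 .
\]
\end{lemma}

\begin{proof}
We may assume that $|x-y|$ is small. By compactness, we may also assume that, after a rotation, $\{f\ge0\}$ is locally the epigraph of one of finitely many $C^{1,\alpha}$-functions $h$ on a ball $U\subseteq\R^{n-1}$, and that the projection $x'$ of $x$ stays away from $\p U$. By Taylor's formula, it suffices to show
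\begin{equation}\label{eq:grad}
|\nabla h(x')-\nabla h(y')|\lesssim d(x,N_2)^{\alpha-1}|x'-y'|,\qquad y'\in U.
\end{equation}
This is clear if $\alpha=1$. Otherwise $\nabla h$ is definable and $\alpha$-H\"older. By \cite[Proposition 2.7]{PR}, there is a closed definable set $A\subseteq U$ of dimension at most $n-2$ such that $h$ is $C^2$ outside $A$ and
\[
|\nabla^2h|\lesssim d(\cdot,A\cup\p U)^{\alpha-1}.
\]
The graph of $h|_A$ is a finite union of rotated Lipschitz graphs of dimension at most $n-2$, by \cite[Proposition 1.4]{KP}. So it is $2$-thin, and we add it to $N_2$. Now \eqref{eq:grad} follows from the mean value theorem if $|x'-y'|\le\frac12d(x',A\cup\p U)$, and from the H\"older condition otherwise.
\end{proof}

\begin{definition}[Good pairs]
A pair of points $x,y\in\ol D$ is \emph{good} if $\<\n(x),x-y\>\le\kappa(x)|x-y|^2$ in case $x\in\p D\setminus N_2$, and the same holds with $x$ and $y$ exchanged.
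\end{definition}

\subsection{Local models}
For independent unit vectors $\nu_1,\nu_2\in\R^2$, let $H_i:=\{a:\<a,\nu_i\>\ge0\}$. The associated \emph{sectors} are $Q=H_1\cap H_2$ (convex) and $Q=H_1\cup H_2$ (reentrant). Their faces are the rays $F_i:=\p Q\cap\p H_i$.

\begin{lemma}\label{lem:model}
There are $c_1>0$ and $\theta\in[\frac12,1)$ with the following property. Let $x\in\ol D$, $0<s\le c_1\min\{1,d(x,N_3)\}$, and $B:=B(x,s)$. Then either $B\subseteq D$, or $\ol D\cap B=\{f\ge0\}\cap B$ for a face function $f$, or there are a map $u:B\to\R^2$ and a sector $Q$ such that:
\begin{enumerate}
\item the $\<u,\nu_i\>$ are face functions and $|\<\nu_1,\nu_2\>|\le\theta$;
\item $\ol D\cap B=u^{-1}(Q)$ and $\Sigma\cap B=u^{-1}(0)$;
\item $\Pi:=Du(x)$ has orthonormal rows and $\|Du-\Pi\|\lesssim s^\alpha$ on $B$;
\item $\min\{s,d(y,\Sigma)\}\approx\min\{s,|u(y)|\}$ for $y\in B(x,s/2)$.
\end{enumerate}
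\end{lemma}

In the last case we call $B$ a \emph{wedge ball}.

\begin{proof}
Suppose that $B$ meets $\p D$. For small $c_1$, it lies well inside a chart, and $\Phi(B)\subseteq B':=B(\Phi(x),Cs)$. If only one wall meets $B'$, we are in the second case. Otherwise let $E$ be the intersection of two walls meeting $B'$. Then $B'$ lies in a ball $B''$ of radius $O(s)$ centered on $E$. If $c_1$ is small, every wall meeting $B''$ contains $E$, since otherwise $d(x,N_3)\lesssim s$.

Thus $P$ agrees in $B''$ with the product of $E$ and a union of planar angles. There is only one angle, because $D$ is Lipschitz. If it equals $\pi$, we are again in the second case. If not, it is bounded by the kernels of two independent forms $\ell_1,\ell_2$. We compose $(\ell_1\circ\Phi,\ell_2\circ\Phi)$ with a linear automorphism of $\R^2$ to achieve (3). This automorphism and its inverse are bounded, as there are finitely many charts and walls. The other assertions follow since $\Phi$ is bi-Lipschitz.
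\end{proof}

\begin{lemma}\label{lem:good}
Let $B$ be as in Lemma \ref{lem:model}, $y,y'\in\ol D\cap B$, and $c_2:=\frac14\sqrt{1-\theta^2}$. If $B$ is a reentrant wedge ball, assume that $|u(y)-u(y')|\le c_2|u(y)|$. Then $y,y'$ is a good pair. In a wedge ball we have moreover
\begin{equation}\label{eq:side}
u(y)\in F_i\implies u(y')\in H_i,\qquad u(y')\in F_i\implies u(y)\in H_i .
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:curv}, we only have to check \eqref{eq:side} for reentrant $Q$. If $a\in F_1\setminus\{0\}$, then $\<a,\nu_2\>\le-4c_2|a|$. So a point $a'\in Q$ with $|a-a'|\le2c_2|a|$ lies outside $H_2$, hence in $H_1$. The same holds with the indices exchanged.
\end{proof}

\section{Reflecting Brownian motion}\label{sec:rbm}

\subsection{Uniqueness in law}
We recall some facts about the diffusion on $\ol D$ associated with the Dirichlet form $\frac12\int_D|\nabla f|^2$; see \cite{BH90,BH91} and \cite[Theorem 3.2.9]{D}. It has a continuous transition density with
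\begin{equation}\label{eq:gauss}
p_t(x,y)\lesssim t^{-n/2}e^{-c|x-y|^2/t},\qquad 0<t\le3 .
\end{equation}
From every starting point $x$ it solves \eqref{eq:Sk}, and
\begin{equation}\label{eq:revuz}
\E\int_0^tf(X_s)\,dL_s=\frac12\int_0^t\int_{\p D}p_s(x,y)f(y)\,d\sigma(y)\,ds,\qquad f\ge0,
\end{equation}
where $\sigma$ is surface measure. The set $\Sigma$ has finite $(n-2)$-dimensional measure and hence capacity zero. Since there is a transition density, $\Sigma$ is not hit at positive times \cite[Theorems 4.1.2 and 4.2.1]{FOT}.

\begin{lemma}\label{lem:law}
Every solution of \eqref{eq:Sk} has the law of this diffusion.
\end{lemma}

\begin{proof}
Uniqueness in law holds in bounded $C^{1,\alpha}$-domains; see \cite[Theorem 4.2]{BH00} and \cite[Remark 3.8]{BB08}. By localization and the polarity of $\Sigma$, this gives the assertion if $X_0\notin\Sigma$.

Let $X_0\in\Sigma$. Until $X$ leaves $\Sigma$, it equals $X_0+W$. As $\Sigma$ is a null set, the times $\tau_k:=\inf\{t:d(X_t,\Sigma)\ge1/k\}$ tend to $0$. The process $X_{\tau_k+\cdot}$ is the diffusion started at $X_{\tau_k}$. Let $k\to\infty$ and use the continuity of $p_t$.
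\end{proof}

Conditionally on the past, a solution shifted by a stopping time is again a solution. So all estimates below may be applied after stopping times.

\subsection{Basic estimates}

\begin{lemma}\label{lem:est}
For every solution, $0<t\le3$, and $\lambda,R>0$,
\begin{gather}
\P\Big(\sup_{s\le t}|X_s-X_0|\ge\lambda\sqrt t\Big)\lesssim e^{-c\lambda^2},\label{eq:exit}\\
\P\big(d(X_t,N_j)\le R\big)\lesssim(R/\sqrt t)^j,\qquad j=1,2,3,\label{eq:near}\\
\E L_t\lesssim\sqrt t,\qquad \E\int_0^1\kappa(X_s)\,dL_s\lesssim1.\label{eq:L}
\end{gather}
\end{lemma}

\begin{proof}
The first estimate is a standard consequence of \eqref{eq:gauss} and the strong Markov property. For the others, sum over a grid of cubes of side $\sqrt t$. For $R\le\sqrt t$, the $R$-neighborhood of $N_j$ meets each cube in volume $\lesssim R^jt^{(n-j)/2}$. This gives \eqref{eq:near}.

The part of $\p D$ in a cube has measure $\lesssim t^{(n-1)/2}$, and the part within distance $R$ of $N_2$ has measure $\lesssim Rt^{(n-2)/2}$. Summing over dyadic $R$, we find that the integral of $\kappa\,d\sigma$ over a cube is $\lesssim t^{(n-2+\alpha)/2}$. Hence $\int p_t\,d\sigma\lesssim t^{-1/2}$ and $\int p_t\kappa\,d\sigma\lesssim t^{\alpha/2-1}$. Now apply \eqref{eq:revuz}.
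\end{proof}

\section{Stability of solutions}\label{sec:stab}

Let $(X,L)$ and $(Y,L')$ be solutions driven by $W$, and put $Z:=X-Y$. The process $Z$ has finite variation, and $dL$, $dL'$ do not charge the times spent in $N_2$. If $X,Y$ is a good pair throughout $[t_0,t_1]$, Gronwall's inequality gives
\begin{equation}\label{eq:gron}
|Z_{t_1}|\le|Z_{t_0}|\exp\int_{t_0}^{t_1}\big(\kappa(X)\,dL+\kappa(Y)\,dL'\big).
\end{equation}

\subsection*{Overview of the proof}
By \eqref{eq:L} and \eqref{eq:gron}, the task is to show that a close pair tends to remain good. We do this over longer and longer periods:
\begin{enumerate}
\item until the distance to an edge has doubled or halved;
\item during one visit to a neighborhood of an edge;
\item during a time interval $[t,2t]$.
\end{enumerate}
In a fourth step we handle the initial period and conclude by iteration.

\subsection*{Step 1}
Fix a wedge ball $B(x,s)$ on which $\|Du-\Pi\|\le\delta$. As long as both processes are in this ball, we write
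\[
\xi:=u(X),\qquad\eta:=u(Y),\qquad\zeta:=\xi-\eta,\qquad q:=|\zeta|/|\xi|.
\]
Suppose that $\rho:=|\xi_0|>0$. Let $\tau$ be the first time at which
\[
|\xi_t|\in\{\rho/2,2\rho\}\qquad\text{or}\qquad t/\rho+|W_t|+L_t+L'_t=\delta^{-1/4}\rho .
\]
We call the passage from time $0$ to time $\tau$ a \emph{move}. It is \emph{complete} if $|\xi_\tau|\in\{\rho/2,2\rho\}$.

\begin{lemma}\label{lem:step}
There are $c_0,\gamma,\delta_0\in(0,1)$ with the following property. Let $\delta\le\delta_0$, $X_0,Y_0\in B(x,s/4)$, and $\rho\le\delta s$. If $Q$ is reentrant, assume $q_0\le c_0$. Then:
\begin{enumerate}
\item up to time $\tau$, the pair is good and both processes stay within distance $\delta^{3/4}s$ of their starting points;
\item each of the events $|\xi_\tau|=2\rho$ and $|\xi_\tau|=\rho/2$ has probability $\frac12+O(\delta^{1/8})$;
\item if $Q$ is reentrant, then $\E q_\tau^\gamma\le q_0^\gamma+C\delta^{\gamma/4}$.
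\end{enumerate}
\end{lemma}

\begin{proof}
The bound on the displacement is clear from the definition of $\tau$. Split $L=L^1+L^2$ according to the face $F_i$ containing $\xi$, and put
\[
\tilde\xi:=\xi_0+\Pi W+\nu_1L^1+\nu_2L^2 .
\]
Define $\tilde\eta$ in the same way, and let $\tilde\zeta:=\tilde\xi-\tilde\eta$. On the $i$-th face, $\n$ is the normalization of $Du^T\nu_i$, so that $\Pi\n=\nu_i+O(\delta)$. Therefore
\begin{equation}\label{eq:err}
|\xi-\tilde\xi|,\ |\eta-\tilde\eta|\le e:=C\delta^{3/4}\rho\qquad\text{on }[0,\tau].
\end{equation}

(1) By Lemma \ref{lem:good}, we may assume that $Q$ is reentrant. As long as $q\le c_2$, \eqref{eq:side} and \eqref{eq:err} give
\[
d|\tilde\zeta|^2=2\sum_i\<\tilde\zeta,\nu_i\>(dL^i-dL'^i)\le4e\,(dL+dL').
\]
Since $L+L'\le\delta^{-1/4}\rho$, it follows that
\begin{equation}\label{eq:mono}
|\zeta_{t'}|\le|\zeta_t|+C\delta^{1/4}\rho,\qquad t\le t'.
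\end{equation}
If $c_0\le c_2/4$ and $\delta_0$ is small, this keeps $q$ below $c_2$. By continuity, $q<c_2$ and \eqref{eq:mono} hold on all of $[0,\tau]$.

(2) Let $t_1:=\frac12\delta^{-1/4}\rho^2$. If $\tau>t_1$, then $d(X_{t_1},N_2)\lesssim\rho$, which has probability $O(\delta^{1/4})$ by \eqref{eq:near}. If $\tau\le t_1$ and the move is incomplete, then
\[
\sup_{t\le t_1}|W_t|+L_{t_1}+L'_{t_1}\ge\tfrac12\delta^{-1/4}\rho .
\]
By \eqref{eq:L}, this has probability $O(\delta^{1/8})$. So the move is complete with probability $1-O(\delta^{1/8})$.

Put $\ell:=\log(|\xi_\tau|/\rho)$. The function $\log|\cdot|$ is harmonic in the plane, and $|\<\tilde\xi,\nu_i\>|\le e$ on the support of $dL^i$. It\^o's formula for $\log|\tilde\xi|$ yields
\begin{equation}\label{eq:fair}
\E\ell=O(\delta^{1/2}).
\end{equation}
Now (2) follows, since $|\ell|\le\log2$ with equality for complete moves.

(3) We steer the pair against both faces in turn. Number the faces so that $\xi_0$ lies between $F_1$ and the bisector of $Q$. Let $\Gamma_i\subseteq Q$ be the arc of the unit circle between $F_i$ and the bisector. In a neighborhood of $\Gamma_i$, whose width depends only on $\theta$, the sector $Q$ agrees with $H_i$.

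Choose a path $\omega:[0,1]\to\Gamma_1\cup\Gamma_2$ as follows. On $[0,\frac12]$ it runs in $\Gamma_1$ from $\xi_0/\rho$ to $F_1$, rests there, and runs to the bisector. On $[\frac12,1]$ it runs in $\Gamma_2$ to $F_2$ and rests there. Let $\lambda_i$ increase from $0$ to $1$ during the rest at $F_i$ and be constant otherwise. We can arrange that
\[
g:=\omega-\omega(0)-\lambda_1\nu_1-\lambda_2\nu_2
\]
has a universally bounded Lipschitz constant. Let $G$ be the event that the move is complete and $|\rho^{-1}\Pi W_{\rho^2t}-g(t)|\le c_0$ for $t\le1$. By the Cameron--Martin theorem and (2), $\P(G)\ge p_0(c_0)>0$ if $\delta_0$ is small.

We need an approximate form of Skorokhod's lemma. Let $b$ and $l$ be continuous, with $l$ nondecreasing and $l_0=0$. Suppose that $b+l\ge-e$ and that $l$ increases only where $b+l\le e$. Then
\begin{equation}\label{eq:skor}
\Big|\,l_t-\sup_{t'\le t}\max\{0,-b_{t'}\}\Big|\le e .
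\end{equation}
The lower bound for $l_t$ is immediate. For the upper bound, consider the last point of increase of $l$ in $[0,t]$.

Apply \eqref{eq:skor} to $b=\<\xi_0+\Pi W,\nu_1\>$ and $b'=\<\eta_0+\Pi W,\nu_1\>$. On $G$, both $\xi/\rho$ and $\eta/\rho$ follow $\omega$ up to an error $O(c_0+\delta^{3/4})$, as long as they are in the neighborhood of $\Gamma_1$. For small $c_0$, they thus stay there until time $\rho^2/2$, and the move does not end earlier. Only $F_1$ acts in this period. At its end, $b$ and $b'$ have both taken negative values, so \eqref{eq:skor} gives $|\<\tilde\zeta,\nu_1\>|\le2e$. Hence $\tilde\zeta_{\rho^2/2}=P_1\zeta_0+O(e)$, where $P_i$ is the orthogonal projection onto $\nu_i^\perp$.

The same argument on $[\rho^2/2,\rho^2]$ gives $\tau>\rho^2$ and $\tilde\zeta_{\rho^2}=P_2P_1\zeta_0+O(e)$. Since $\|P_2P_1\|\le\theta$, we obtain from \eqref{eq:mono} that, in all cases,
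\[
q_\tau\le\exp(-\ell)\,\theta^{\mathbf 1_G}q_0+C\delta^{1/4}.
\]
By \eqref{eq:fair},
\[
\E\big[\exp(-\gamma\ell)\,\theta^{\gamma\mathbf 1_G}\big]\le1-\gamma p_0\log(1/\theta)+C\gamma\delta^{1/2}+C\gamma^2\le1
\]
for small $\gamma$ and $\delta_0$. The subadditivity of $t\mapsto t^\gamma$ gives (3).
\end{proof}

\subsection*{Step 2}
We keep the wedge ball $B(x,s)$ and decrease $\delta_0$ if necessary.

\begin{lemma}\label{lem:visit}
Let $\delta\le\delta_0$, $X_0=x$, $0<R:=d(x,\Sigma)\le\delta^2s$, and $|Z_0|\le\delta^2R$. With probability $1-O(\delta^{\gamma/32})$, the pair is good until $d(X,\Sigma)$ first equals $2R$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:model}(4), $|\xi_0|\approx R$, and there is a constant integer $J\ge1$ such that $|u|\ge2^J|\xi_0|$ implies $d(\cdot,\Sigma)\ge2R$ in $B(x,s/2)$. Perform up to $m:=\lceil\delta^{-\gamma/16}\rceil$ successive moves. Stop after a move if
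\begin{itemize}
\item[(a)] it was incomplete, or
\item[(b)] $Q$ is reentrant and $q>c_0$, or
\item[(c)] $|\xi|=2^J|\xi_0|$.
\end{itemize}
The total displacement is at most $m\delta^{3/4}s\le s/8$. So Lemma \ref{lem:step} applies to each move, and the pair is good throughout. It suffices to show that (c) occurs with the asserted probability.

Case (a) has probability $O(m\delta^{1/8})$. By Lemma \ref{lem:step}(3) and optional stopping, (b) has probability $O(\delta^{2\gamma}+m\delta^{\gamma/4})$. By Lemma \ref{lem:step}(2), the successive values of $\log_2(|\xi|/|\xi_0|)$ can be coupled with a simple random walk, outside an event of probability $O(m\delta^{1/8})$. Such a walk avoids $J$ during $m$ steps with probability $O(m^{-1/2})$. All these bounds are $O(\delta^{\gamma/32})$.
\end{proof}

\subsection*{Step 3}

\begin{proposition}\label{prop:dyadic}
Let $r>0$ and $0<t\le1$. Outside an event of probability $O((r/\sqrt t)^c)$, the pair is good at every time $t'\in[t,2t]$ such that $|Z|\le r$ on $[t,t']$.
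\end{proposition}

\begin{proof}
We may assume that $\epsilon:=r/\sqrt t$ is small. Set
\[
s:=\epsilon^{1/3}\sqrt t,\qquad R:=\epsilon^{2/3}\sqrt t,\qquad\delta:=\epsilon^{\alpha/6}.
\]
Then $s^\alpha\le\delta^2$, $R\le\delta^2s$, and $r\le\delta^2R$.

Suppose that $X$ comes within distance $s/c_1$ of $N_3$ during $[t,2t]$. By \eqref{eq:exit}, with conditional probability at least $\frac12$ it then stays within distance $O(s)$ of $N_3$ for time $cs^2$. By \eqref{eq:near}, the expected time spent there during $[t,3t]$ is $\lesssim s^3/\sqrt t$. So this event has probability $O(\epsilon^{1/3})$, and we discard it. We also discard the event $d(X_t,\Sigma)\le R$, which has probability $O(\epsilon^{4/3})$.

Now Lemma \ref{lem:model} applies to $B(X_{t'},s)$ for all $t'\in[t,2t]$. By Lemmas \ref{lem:model}(4) and \ref{lem:good}, the pair is good whenever $|Z|\le r$ and $d(X,\Sigma)\ge R$.

The other times belong to \emph{visits}. A visit begins when $d(X,\Sigma)$ drops to $R$ and ends when it next equals $2R$. By \eqref{eq:exit}, each visit lasts at least $cR^2$ with conditional probability at least $\frac12$. So the expected number of visits beginning in $[t,2t]$ is
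\[
\lesssim R^{-2}\int_t^{3t}\P\big(d(X_{t'},N_2)\le2R\big)\,dt'\lesssim1 .
\]
At the beginning of a visit, $B(X,s)$ meets $\Sigma$ and is therefore a wedge ball. Apply Lemma \ref{lem:visit} to each visit which begins with $d(X,N_3)\ge s/c_1$ and $|Z|\le r$. The total probability of failure is $O(\delta^{\gamma/32})$.
\end{proof}

\subsection*{Step 4}

\begin{proposition}\label{prop:pos}
There are $K\ge1$ and $p\in(0,1)$ such that, for all $r>0$, $|Z_0|\le r$ implies $\P(\sup_{t\le1}|Z_t|\le Kr)\ge p$.
\end{proposition}

\begin{proof}
Since $D$ is bounded, we may assume that $r$ is small compared with the constants chosen below. By \eqref{eq:L}, there is $K_1\ge1$ such that the exponential in \eqref{eq:gron}, taken over $[0,1]$, is at most $K_1$ with probability at least $\frac34$.

Assume first that $d(X_0,\p D)\ge K_2r$, and let $t_0:=K_2r^2$. With probability $1-O(e^{-cK_2})$, neither process meets $\p D$ before $t_0$, so that $Z_{t_0}=Z_0$. Apply Proposition \ref{prop:dyadic}, with $2K_1r$ in place of $r$, to all $t=2^jt_0\le1$, $j\ge0$. With probability $1-O((K_1/\sqrt{K_2})^c)$, the pair is good on $[t_0,1]$ until $|Z|$ exceeds $2K_1r$. We fix $K_2$ so large that all three events occur together with probability at least $\frac12$. Then \eqref{eq:gron} and continuity give $|Z|\le K_1r$ on $[0,1]$.

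Now let $X_0$ be arbitrary. By \eqref{eq:exit} and \eqref{eq:near}, there are $K_3,c_3>0$ such that, with probability at least $\frac12$, both processes stay in $B(X_0,K_3r)$ up to time $r^2$ and are then at distance at least $c_3r$ from $\p D$. Since $D$ is Lipschitz, there are constants $a,r_1>0$ and a unit vector $v$, depending on $X_0$, such that
\[
B(y,d)\subseteq D\implies B\big(y+\lambda v,a(d+\lambda)\big)\subseteq D
\]
for $y\in B(X_0,r_1)$, $0<d\le r_1$, and $0\le\lambda\le r_1$. Let $K_4:=2K_2K_3/a$, and consider the event
\[
|W_{r^2+t}-W_{r^2}-K_4tv/r|<ac_3r\qquad\text{for all }t\le r^2 .
\]
It is independent of the past up to time $r^2$, and its probability is a positive constant. If it occurs as well, neither process meets $\p D$ during $[r^2,2r^2]$. At time $2r^2$ we then have $|Z|\le2K_3r$ and $d(X,\p D)\ge K_2\cdot2K_3r$. The first case applies from this time on.
\end{proof}

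\begin{proof}[Proof of Theorems \ref{thm:C11}--\ref{thm:stab}]
Let $T_0:=0$ and, for $j\ge1$, let $T_j$ be the first time at which $|Z|=(2K)^jr$. Proposition \ref{prop:pos}, applied at $T_j$, gives $\P(T_{j+1}\le1)\le(1-p)\P(T_j\le1)$. So $\P(T_j\le1)\le(1-p)^j$, which proves Theorem \ref{thm:stab}.

If $X_0=Y_0$, take $\lambda=r^{-1/2}$ and let $r\to0$. We get $X=Y$ on $[0,1]$ and, by repetition, on $[0,\infty)$. Weak solutions exist by Section \ref{sec:rbm}, so the Yamada--Watanabe argument \cite[Theorem IX.1.7]{RY} provides strong ones.
\end{proof}

\section{A semialgebraic cone without pathwise uniqueness}\label{sec:cone}

\subsection{The manifold}
Let $k:=200$ and identify $\R^n$, $n=3k^2$, with the space of triples of real $k\times k$ matrices. Consider
\[
M:=\{(a_1,a_2,a_3)\in SO(k)^3:a_1a_2a_3=I\}.
\]
This is a compact connected algebraic submanifold of the sphere of radius $\varrho:=\sqrt{3k}$, of dimension $k(k-1)$. The linear isometries $a_i\mapsto g_ia_ig_{i+1}^{-1}$, with $g_i\in SO(k)$ and indices modulo $3$, act transitively on $M$. At $p=(I,I,I)$, the tangent and normal spaces are
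\begin{align*}
T&=\{(v_1,v_2,v_3):v_i\text{ skew},\ v_1+v_2+v_3=0\},\\
T^\perp&=\{(\sigma_1+\tau,\sigma_2+\tau,\sigma_3+\tau):\sigma_i\text{ symmetric},\ \tau\text{ skew}\}.
\end{align*}
The curve $(\exp(tv_i+t^2\tau/2))_i$ lies in $M$ to second order exactly if $3\tau=-[v_1,v_2]$. So the second fundamental form is
\[
\II(v,v')_i=\tfrac12(v_iv_i'+v_i'v_i)-\tfrac16\big([v_1,v_2']+[v_1',v_2]\big).
\]
In particular, $\|\II\|^2\le\frac43$. For $w\in T^\perp$, define $S_w:T\to T$ by $\<S_wv,v'\>=\<w,\II(v,v')\>$.

\begin{lemma}\label{lem:II}
For $v\in T$ and $w\in T^\perp$,
\[
|\II(v,\cdot)|^2=\Big(\frac k6+\frac{k-2}{36}\Big)|v|^2,\qquad|S_w|^2\ge\frac{k-2}{18}|w|^2 .
\]
\end{lemma}

\begin{proof}
A standard Gaussian skew matrix $g$ satisfies $\E[gag]=\frac12(a^T-\operatorname{tr}(a)I)$ for all matrices $a$. For skew $a$ and symmetric $\sigma$, this gives
\[
\E|ga+ag|^2=k|a|^2,\quad\E|[g,a]|^2=(k-2)|a|^2,\quad\E|g\sigma+\sigma g|^2\ge(k-2)|\sigma|^2 .
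\]
The components of a standard Gaussian vector $v'\in T$ have covariances $(\delta_{ij}-\frac13)\operatorname{Id}$. So the symmetric parts contribute $\frac23\cdot\frac k4|v|^2$ to $\E|\II(v,v')|^2$. The skew parts contribute
\[
\tfrac3{36}\cdot\tfrac23(k-2)\big(|v_1|^2+|v_2|^2+\<v_1,v_2\>\big)=\tfrac{k-2}{36}|v|^2 .
\]

For $w=(\sigma_i+\tau)_i$, consider the bilinear forms $q_i(a,b):=\frac12\<\sigma_i,ab+ba\>$ and $\omega(a,b):=\<\tau,[a,b]\>$ on skew matrices. We have $|q_i|^2\ge\frac{k-2}4|\sigma_i|^2$, $|\omega|^2=(k-2)|\tau|^2$, and
\[
\<S_wv,v'\>=\sum_iq_i(v_i,v_i')-\tfrac12\big(\omega(v_1,v_2')-\omega(v_2,v_1')\big).
\]
Square this and average over independent standard Gaussian $v,v'\in T$. The $q_i$ are symmetric and $\omega$ is antisymmetric, so mixed terms vanish and
\[
|S_w|^2=\tfrac13\sum_i|q_i|^2+\tfrac19\Big|\sum_iq_i\Big|^2+\tfrac16|\omega|^2 .
\]
Since $|w|^2=\sum_i|\sigma_i|^2+3|\tau|^2$, the lemma follows.
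\end{proof}

Let $\pi$ be the nearest point projection onto $M$. It is analytic in a conical neighborhood of $M$ and homogeneous of degree $0$.

\begin{lemma}\label{lem:form}
For $p\in M$ and $z\in\R^n$, the map $A_z:=D^2\pi(p)(z,\cdot)$ satisfies
\[
|A_z|^2+\<D\pi(p)z,D(\Delta\pi)(p)z\>-3\|A_z\|^2\ge3|z|^2 .
\]
\end{lemma}

\begin{proof}
By symmetry, let $p=(I,I,I)$. Write $z=v+w\in T\oplus T^\perp$. Then $D\pi(p)z=v$ and
\[
A_z(v'+w')=\II(v,v')+S_wv'+S_{w'}v .
\]
Hence $|A_z|^2=2|\II(v,\cdot)|^2+|S_w|^2$ and $\|A_z\|^2\le\frac83|z|^2$.

Simultaneous conjugation by $SO(k)$ and cyclic permutation of the factors preserve $M$ and $p$. The vector $\Delta\pi(p)=\operatorname{tr}\II$ is invariant under both, so it is a multiple of $p$. As $\<\operatorname{tr}\II,p\>=-\dim M$, we find $\Delta\pi(p)=-\frac{k-1}3p$. By transitivity this holds on all of $M$, whence $D(\Delta\pi)(p)v=-\frac{k-1}3v$.

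The bilinear form $\<v,D(\Delta\pi)(p)w\>$ on $T\times T^\perp$ is invariant as well. It vanishes for $w=(\tau,\tau,\tau)$, since $T$ has no nonzero cyclically invariant vector. It vanishes for symmetric $w$, since there is no nonzero $SO(k)$-equivariant map from skew to symmetric matrices.

By Lemma \ref{lem:II}, the left-hand side of the assertion is thus at least
\[
\tfrac{k+4}{18}|v|^2+\tfrac{k-2}{18}|w|^2-8|z|^2\ge3|z|^2 .\qedhere
\]
\end{proof}

\subsection{The cone}
For small $\epsilon>0$, let $\cK$ be the set of $x\ne0$ which make an angle less than $\epsilon$ with some point of $M$. It is a connected open semialgebraic cone. It is defined by $f>0$, where
\[
f(x):=\<x,\pi(x)\>-\varrho|x|\cos\epsilon,\qquad\nabla f(x)=\pi(x)-\varrho\cos\epsilon\,\frac x{|x|}.
\]
On $\p\cK\setminus\{0\}$, the gradient has constant length $\varrho\sin\epsilon$ and is normal to $M$ at $\pi(x)$. So this set is an analytic hypersurface, and on it
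\begin{equation}\label{eq:neu}
\<x,\n(x)\>=0,\qquad D\pi(x)\n(x)=0 .
\end{equation}
For $x,y\in\ol\cK\setminus\{0\}$ we set
\begin{gather*}
V:=\pi(x)-\pi(y),\qquad A:=D\pi(x)-D\pi(y),\qquad b:=\Delta\pi(x)-\Delta\pi(y),\\
\Xi:=|A|^2+\<V,b\>-3\|A\|^2,\qquad h:=\varrho^2/\min\{|x|,|y|\}^2 .
\end{gather*}
By homogeneity, $|\Xi|\lesssim h$.

\begin{lemma}\label{lem:Xi}
If $\epsilon$ is small enough, then $|V|\le\epsilon$ implies $\Xi\ge h|V|^2$.
\end{lemma}

\begin{proof}
In this proof, implied constants do not depend on $\epsilon$. By symmetry and scaling, let $|x|=\varrho$ and $|y|=r\varrho$ with $r\ge1$, so that $h=1$. Put $p:=\pi(x)$ and $z:=x-y$.

If $r\le1+\epsilon_1$, then $x$ and $y$ are within distance $O(\epsilon+\epsilon_1)$ of $p$. Up to errors $O((\epsilon+\epsilon_1)|z|)$, the quantities $V$, $A$, and $b$ equal $D\pi(p)z$, $A_z$, and $D(\Delta\pi)(p)z$. Lemma \ref{lem:form} gives $\Xi\ge2|z|^2\ge|V|^2$ if $\epsilon\le\epsilon_1$ and $\epsilon_1$ is small. We fix such an $\epsilon_1$.

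If $r>1+\epsilon_1$, then $A=(1-1/r)D\pi(p)+O(\epsilon)$ and $\<V,b\>=O(\epsilon)$. So $\Xi\ge(\dim M-3)(1-1/r)^2-O(\epsilon)\ge\epsilon^2$ for small $\epsilon$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:cone}}
Fix $\epsilon$ as in Lemma \ref{lem:Xi}. By \eqref{eq:neu}, the norm of any solution is a Bessel process of dimension $n$. It does not vanish at positive times. In smooth domains the deterministic Skorokhod problem has a unique solution, which depends continuously on the driving path \cite{LS}. So there is a unique strong solution from each point other than $0$.

Let $X,Y$ start at two distinct points of $M$ and be driven by the same $W$. Evaluate $V,A,b,\Xi,h$ along $(X,Y)$. By \eqref{eq:neu},
\[
dV=A\,dW+\tfrac12b\,dt .
\]
By It\^o's formula and Lemma \ref{lem:Xi}, the drift of $|V|^{-1}$ is at most
\[
-\frac{\Xi}{2|V|^3}\le h\Big(C-\frac1{2|V|}\Big).
\]
Moreover, $\E h_t\lesssim1/(1+t)$, because $|X|$ and $|Y|$ are Bessel processes. Localization and Fatou's lemma show that $V$ never vanishes and
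\[
\E\int_0^T\frac{h_t}{|V_t|}\,dt\lesssim\log(2+T).
\]
Hence there are $t_j\to\infty$ with $t_j\E[h_{t_j}/|V_{t_j}|]\lesssim1$. The processes $X^j_t:=t_j^{-1/2}X_{t_jt}$ and $Y^j_t:=t_j^{-1/2}Y_{t_jt}$ are solutions driven by a common Brownian motion. Their starting points tend to $0$, and
\begin{equation}\label{eq:neg}
\E\big[\,|X^j_1|^{-2}\,|\pi(X^j_1)-\pi(Y^j_1)|^{-1}\big]\lesssim1 .
\end{equation}

We pass to the limit. Since $|\Delta f(x)|\lesssim1/|x|$, It\^o's formula for $f$ and the Bessel property give
\[
\E\sup_{t\le\eta}|X^j_t|+\E L^j_\eta\lesssim\sqrt\eta+t_j^{-1/2},\qquad\eta>0 .
\]
On each interval $[\eta,T]$, the process $X^j$ stays in a compact subset of $\ol\cK\setminus\{0\}$ with probability close to $1$, uniformly in $j$. There $(X^j,L^j-L^j_\eta)$ is a continuous function of $X^j_\eta$ and the driving path. The same holds for $Y^j$. So the joint laws of the two solutions and the Brownian motion are tight. Any limit consists of two processes started at $0$ which solve \eqref{eq:Sk}, with a common Brownian motion, on each $[\eta,\infty)$ and hence on $[0,\infty)$. By \eqref{eq:neg} and Fatou's lemma, they differ almost surely at time $1$. This proves existence and (2).

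Let $X$ be any solution started at $0$. For $t\ge\eta>0$ it has the skew product form
\[
X_t=|X_t|\,\Theta\Big(\int_\eta^t|X_s|^{-2}ds\Big).
\]
Here $\Theta$ is reflecting Brownian motion in $\ol\cK\cap S^{n-1}$, independent of the radial part given the past up to time $\eta$. This spherical domain is smooth, compact, and connected. So $\Theta$ converges to the uniform distribution, uniformly in its starting point. The integral tends to $\infty$ as $\eta\to0$. Thus $X_t/|X_t|$ is uniform and independent of $|X_t|$, for every $t>0$. This determines the law of $X$ and proves (1).

Finally, $W$ is the martingale part of $X$, so the joint law of $(X,W)$ is unique too. If one solution were strong, every solution would be the same function of its Brownian motion, contrary to (2). This proves (3).\qed

\section{Further applications}\label{sec:appl}

\subsection{Semialgebraic domains in the plane}

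\begin{corollary}
The conclusions of Theorems \ref{thm:C11} and \ref{thm:stab} hold in every bounded semialgebraic Lipschitz domain $D\subseteq\R^2$, whatever its Lipschitz constant.
\end{corollary}

\begin{proof}
Near $z\in\p D$, the boundary consists of two semialgebraic arcs. They are $C^{1,\alpha}$ up to $z$ for some $\alpha>0$, by Puiseux's theorem, and their tangent rays are distinct. If the rays are opposite, $\p D$ is a $C^{1,\alpha}$-curve near $z$. Otherwise prolong each arc by the opposite tangent ray. The two resulting curves are transversal, and their defining functions form a chart. So $D$ is a definable $C^{1,\alpha}$-polyhedron.
\end{proof}

\subsection{Dependence on the starting point}

\begin{corollary}
Let $D$ and $\beta$ be as in Theorem \ref{thm:stab}, and let $X^x$ be the strong solution started at $x$. For $0<\beta'<\beta$ there is $C'>0$ such that
\[
\E\sup_{t\le1}|X^x_t-X^y_t|^{\beta'}\le C'|x-y|^{\beta'},\qquad x,y\in\ol D .
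\]
Moreover, $(X^{x_1},\dots,X^{x_m})$ is a Feller process on $\ol D^m$ for every $m$.
\end{corollary}

\begin{proof}
Integrate the bound of Theorem \ref{thm:stab}. Pathwise uniqueness gives the Markov property of the $m$-point motion, and continuity in probability gives the Feller property.
\end{proof}

\end{document}
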